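\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\newtheorem{prop}{Proposition}
\renewcommand{\theprop}{\Alph{prop}}
\newtheorem*{thmH}{Theorem H}
\newtheorem*{thmG}{Theorem G}
\newtheorem*{thmM}{Theorem M}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

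\title[The sharp condition for homogeneity of the spectrum]{The Sharp Arithmetic Condition for Homogeneity of the Spectrum of Quasi-Periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study discrete Schr\"odinger operators with potential $V(x+n\omega)$, where $V$ is real-analytic and $\omega$ is irrational. Let $L$ be the Lyapunov exponent, $\kappa$ Avila's acceleration, and $\beta$ the exponential rate at which $\omega$ is approximated by rationals. We prove that the spectrum is homogeneous in the sense of Carleson wherever $L>2\kappa\beta$, with asymptotically optimal density. In the same regime the integrated density of states is H\"older continuous and the gaps decay exponentially in their labels. The factor $2\kappa$ is best possible. The spectrum of the almost Mathieu operator is homogeneous if $|\log|\lambda||>2\beta$ and is not homogeneous if $|\log|\lambda||<2\beta$. Both alternatives occur on the line $|\log|\lambda||=2\beta>0$.
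\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be real-analytic on $\T=\R/\Z$ and let $\omega$ be irrational. We study the operators
\begin{equation}\label{H}
[H(x)\varphi](n)=-\varphi(n-1)-\varphi(n+1)+V(x+n\omega)\varphi(n)
\end{equation}
on $\ell^2(\Z)$. We write $\cS=\cS_\omega$ for their common spectrum and $\cN$ for the integrated density of states, viewed either as a function or as a measure. Following Carleson \cite{Car}, a compact set $\cS\subset\R$ is \emph{homogeneous} if, for some $\tau>0$,
\begin{equation}\label{hom}
\mes\bigl(\cS\cap(E-\sigma,E+\sigma)\bigr)\ge\tau\sigma\qquad\text{for all }E\in\cS,\ 0<\sigma\le\diam\cS .
\end{equation}
This is the hypothesis of the inverse spectral theory of Sodin and Yuditskii \cite{SY}. Damanik, Goldstein, Schlag and Voda \cite{DGSV} proved it in the regime of positive Lyapunov exponent, for frequencies with $\|n\omega\|\ge c\,n^{-1}(\log n)^{-a}$. Avila, Last, Shamis and Zhou \cite{ALSZ} showed that some arithmetic condition is necessary. Our aim is to find the right one.

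Let $L(E;y)$ be the Lyapunov exponent at the complex phases $x+iy$, let $L(E)=L(E;0)$, and let $q_k$ be the continued fraction denominators of $\omega$. The acceleration \cite{Avi} and the exponential rate of approximation are
\[
\kappa(E)=\lim_{y\downarrow0}\frac{L(E;y)-L(E)}{2\pi y},\qquad
\beta(\omega)=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k}.
\]

\begin{thmH}
Let $\beta(\omega)<\infty$ and let $K\subset\R$ be a compact set on which
\begin{equation}\label{cond}
L(E)>2\kappa(E)\beta(\omega).
\end{equation}
There exist $\eta,\sigma_0>0$ such that
\begin{equation}\label{dens}
\mes\bigl(\cS\cap(E-\sigma,E+\sigma)\bigr)\ge\sigma-\sigma^{1+\eta}
\end{equation}
for all $E\in\cS\cap K$ and $0<\sigma\le\sigma_0$. In particular:
\begin{enumerate}
\item[(a)] If \eqref{cond} holds on $\cS$, then $\cS$ is homogeneous.
\item[(b)] If $E',E''\notin\cS$ and \eqref{cond} holds on $\cS\cap(E',E'')$, then this set is empty or homogeneous.
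\end{enumerate}
\end{thmH}

\noindent\textbf{Remarks.} (1) If $\beta(\omega)=0$, in particular for every Diophantine $\omega$, then \eqref{cond} just says $L(E)>0$. If $V$ is a trigonometric polynomial of degree $d$ with top Fourier coefficient $v_d$, then $\kappa\le d$, and $L\ge\log|v_d|$ by Herman's bound. So (a) applies when $\log|v_d|>2d\beta(\omega)$.

(2) The leading term in \eqref{dens} is optimal, as one sees at the edge of a gap. The bound in \cite{DGSV} is $\sigma/2$.

(3) The factor $2\kappa$ cannot be lowered for any integer $\kappa\ge1$; see Remark \ref{sharp}.

(4) The paper \cite{DGSV} also treats the union over $x$ of the Dirichlet spectra on a finite interval. We do not consider these sets.

\medskip
Several results on homogeneity have appeared since \cite{DGSV}. Leguil, You, Zhao and Zhou \cite{LYZZ} treated subcritical energies and the noncritical almost Mathieu operator when $\beta(\omega)=0$. Liu and Shi \cite{LS} allowed finite $\beta(\omega)$ at sufficiently small coupling. Yang and Tao \cite{YT} treated large Gevrey potentials with Diophantine frequency. The subcritical results, like the earlier continuum result \cite{DGL}, rest on exponential decay of the gaps. We obtain such decay for positive Lyapunov exponents. Let $G_k$ be the bounded gap, if there is one, on which $\cN\equiv k\omega\pmod 1$. Every bounded gap has such a label \cite{JM,DS}.

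\begin{thmG}
Under the assumptions of Theorem H, the function $\cN$ is H\"older continuous on a neighborhood of $K$. There exist $c,C>0$ such that any distinct gaps $G_k,G_l$ with endpoints in $K$ satisfy
\[
|G_k|\le Ce^{-c|k|},\qquad \dist(G_k,G_l)\ge c\,\|(k-l)\omega\|^{C}.
\]
\end{thmG}

H\"older continuity was proved by Han and Schlag \cite{HS} under the stronger condition $L>4\kappa\beta$. For Diophantine $\omega$, Theorem G shows that two such gaps longer than $e^{-N}$ are at distance at least $aN^{-b}$, with constants $a,b>0$. Whether this holds was asked in \cite{DGSV}.

For the almost Mathieu operator, $V(x)=2\lambda\cos2\pi x$ with $\lambda\ne0$, we locate the transition exactly.

\begin{thmM}
\begin{enumerate}
\item[(a)] If $|\log|\lambda||>2\beta(\omega)$, then $\cS_\omega$ is homogeneous, and the conclusions of Theorems H and G hold with $K=\cS_\omega$.
\item[(b)] If $|\log|\lambda||<2\beta(\omega)$, then $\cS_\omega$ is not homogeneous, and $\cN$ is not H\"older continuous.
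\item[(c)] Let $|\lambda|\ne1$. Among the frequencies with $2\beta(\omega)=|\log|\lambda||$, some have homogeneous spectrum and some do not.
\end{enumerate}
\end{thmM}

The conclusions of (b) were obtained in \cite{ALSZ} for $|\log|\lambda||<\frac23\beta(\omega)$. The threshold $2\beta$ is also the one for localization at completely resonant phases, as conjectured in \cite{AJ} and proved by Liu \cite{Liu1,Liu2}. We do not use those results. The following question remains open.

\medskip
\noindent\underline{Problem.} For general $V$, suppose that $L(E;y)=0$ for $|y|\le h$ and all $E\in\cS$. Does $2\pi h>2\beta(\omega)$ imply that $\cS$ is homogeneous?

\subsection{Description of the Method}
Condition \eqref{cond} is used only once. It guarantees that the transfer matrices grow exponentially off an exponentially small set of phases. This is the large deviation estimate of \cite{HS}. The growth rate may be tiny compared with $L$, so the avalanche principle is not available. Every later step must work with an arbitrary positive rate.

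The main point is that two gaps of length $\delta$ cannot lie within $\delta^{1/(1+\eta)}$ of each other. Suppose they do, and let $\Pi_x$ be the spectral projection for the energies between them. Its trace per site is very small, by H\"older continuity of $\cN$. We contradict this with the following ingredients.
\begin{itemize}
\item There are many \emph{cuts}, that is, bonds where the states in the range of $\Pi_x$ are very small.
\item The trace of $\Pi_x$ between two cuts is almost an integer.
\item This trace is a contour integral of functions that are nearly rational in $x$, of bounded degree. Hence it cannot jump abruptly.
\end{itemize}
It follows that a state which is present for a short interval of phases is present for a much longer one. Iteration makes the trace per site too large. Counting states by local traces of a projection is an idea from the theory of charge transport \cite{Tho,ASS}. Approximating determinants by polynomials in the phase is standard; see \cite{Bou}.

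The converse, Theorem M(b), comes from an operator inequality at the bottom of the spectrum, combined with Aubry duality.

\section{Large Deviations and the Wegner Estimate}

Fix $\rho>0$ such that $V$ is holomorphic near the strip $|\Im z|\le\rho$. Put
\[
M_{[a,b]}(x,E)=\prod_{k=b}^a\begin{bmatrix}V(x+k\omega)-E&-1\\1&0\end{bmatrix},\qquad M_n=M_{[1,n]}.
\]
For a solution of $H(x)\psi=E\psi$ we write $\Psi(n)=(\psi(n+1),\psi(n))^T$, so that $\Psi(b)=M_{[a+1,b]}\Psi(a)$. Let $H_\Lambda$ be the Dirichlet restriction to an interval $\Lambda\subset\Z$, and let $f_\Lambda=\det(H_\Lambda-E)$, with $f_\emptyset=1$ and $f_n=f_{[1,n]}$. The Green functions are $G=(H-E)^{-1}$ and $G_\Lambda=(H_\Lambda-E)^{-1}$. Cramer's rule reads
\begin{equation}\label{cramer}
G_{[a,b]}(m,n)=\frac{f_{[a,m-1]}\,f_{[n+1,b]}}{f_{[a,b]}},\qquad m\le n .
\end{equation}
By the Thouless formula $L(E)=\int\log|E-E'|\,d\cN(E')$, the function $L(a+it)$ increases with $|t|$. By \cite{BJ}, $L$ is jointly continuous in $(\omega,E)$ at irrational $\omega$. Since $L(E;y)$ is convex in $y$ and upper semicontinuous in $E$, the acceleration is upper semicontinuous.

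Let $\cD(b,q_*)$ be the set of irrational frequencies with $\log q_{k+1}\le bq_k$ whenever $q_k\ge q_*$. For fixed $\omega$ and $E$, the next result follows from \cite[Thm.~3.1]{HS}. We need it uniformly in both, so we include a proof.

\begin{prop}\label{ldt}
Let $\omega_0$ be irrational, let $b,q_*>0$, and let $K\subset\R$ be a compact set on which $L>2\kappa b$ at the frequency $\omega_0$. There exist $\gamma,r_0,n_0>0$ and a neighborhood $W$ of $\omega_0$ such that, for all $\omega\in W\cap\cD(b,q_*)$,
\begin{equation}\label{LD}
\mes\{x\in\T:\|M_n(x,E)\|\le e^{\gamma n}\}\le e^{-\gamma n}\qquad(n\ge n_0,\ E\in U),
\end{equation}
where $U=\{E\in\C:\dist(E,K)<r_0\}$.
\end{prop}

\begin{proof}
By compactness we may take $K=\{E_0\}$. Let $L_0$ and $\kappa$ be the exponent and the acceleration at $(\omega_0,E_0)$. Fix a small $\eps>0$. Choose $0<y_0<\min(1,\rho)$ with $L(E_0;\pm y_0)<L_0+2\pi(\kappa+\eps)y_0$ at $\omega_0$. Put
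\[
u(z)=\frac1n\log\|M_n(z,E)\|,\qquad \bar u(y)=\int_\T u(x+iy)\,dx .
\]
For $(\omega,E)$ near $(\omega_0,E_0)$ and large $n$, subadditivity gives $\bar u(\pm y_0)\le L_0+2\pi(\kappa+\eps)y_0$. Continuity gives $\bar u(0)\ge L(\Re E)\ge L_0-\eps y_0$. The Riesz measure $\mu=\Delta u/2\pi$ on $\C/\Z$ satisfies
\[
2\pi\int(y_0-|\Im\zeta|)_+\,d\mu(\zeta)=\bar u(y_0)+\bar u(-y_0)-2\bar u(0).
\]
So its restriction $\mu_0$ to $|\Im\zeta|<\eps y_0$ has mass at most $2\kappa+O(\eps)$. Write
\[
u(z)=h(z)+\int\log|2\sin\pi(z-\zeta)|\,d\mu_0(\zeta).
\]
On $|\Im z|<\eps y_0$ the function $h$ is harmonic and uniformly bounded in $L^1$. Hence its variation on $\T$ is at most $C_\eps$. The kernel has mean $\pi|\Im\zeta|$ over $\T$, so $\int_\T h\ge L_0-O(\eps)$.

Let $q=q_k\le\eps n<q_{k+1}$, and let $J\in[\eps n/2,\eps n]$ be a multiple of $q$. Frequencies near $\omega_0$ share its first denominators. By shrinking $W$ and increasing $n_0$ we can therefore make $q$ as large as we wish. We average over $x+j\omega$, $0\le j<J$. This changes $u(x)$ by $O(\eps)$, because $|u(x+\omega)-u(x)|\le C/n$. By the Denjoy--Koksma inequality, the average of $h$ is at least $\int_\T h-C_\eps/q$.

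For the kernel we use \cite[Lem.~9.7]{AJ}: for real $t$, the sum of $\log|2\sin\pi(t+j\omega)|$ over $0\le j<q$, with its smallest term omitted, is at least $-C\log q$. The points $t+j\omega$, $0\le j<J$, are $1/(2q_{k+1})$-separated. So all omitted terms but one are at least $-\log q_{k+1}\ge-bq$. With $D(t)=\min_{0\le j<J}\|t+j\omega\|$ we get
\[
\frac1J\sum_{0\le j<J}\log|2\sin\pi(t+j\omega)|\ge-b-\frac{C\log q}q+\frac{\log D(t)}J .
\]
Since $|\sin\pi(x-\zeta)|\ge|\sin\pi(x-\Re\zeta)|$, it follows that
\[
u(x)\ge L_0-2\kappa b-O(\eps)-\frac{\Phi(x)}J,\qquad \Phi(x)=\int\log\frac1{D(x-\Re\zeta)}\,d\mu_0(\zeta).
\]
Let $m=2\kappa+1$, which exceeds the mass of $\mu_0$. Jensen's inequality gives $\int_\T e^{\Phi/2m}\le\int_\T D^{-1/2}\le3J$. Hence $\Phi\le\eps J$ off a set of measure $3Je^{-\eps J/2m}$. For small $\eps$ this gives \eqref{LD}.
\end{proof}

Under the assumptions of Theorem H, semicontinuity provides $b>\beta(\omega)$ with $L>2\kappa b$ on $K$. So \eqref{LD} holds. \emph{From here to the end of Section \ref{sec:proofs} we use only \eqref{LD}, and all constants depend only on $V,K,r_0,\gamma,n_0$.} Let $A\ge e$ bound the norms of the one-step matrices for real $x$ and $\dist(E,U)\le1$.

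\begin{prop}\label{wegner}
There is $\alpha\in(0,1)$ such that $\cN([E-\sigma,E+\sigma])\le C\sigma^\alpha$ for all $E\in U\cap\R$ and $\sigma>0$.
\end{prop}

\begin{proof}
It suffices to consider $\sigma=A^{-5n}$ with $n$ large. Let $t=e^{\gamma n/10}$ and $\theta_0=\gamma/(10\log A)$. Call $x$ \emph{regular} if $\|M_\Lambda(x,E)\|>e^{\gamma|\Lambda|}$ for every interval $\Lambda\subset[-n,n]$ with $|\Lambda|\ge\theta_0n$. By \eqref{LD}, the irregular phases have measure at most $(2n+1)^2e^{-\gamma\theta_0n}$. Replacing $E$ by $E'\in[E-\sigma,E+\sigma]$ changes these norms by at most $1$.

We claim that, at a regular phase, every real solution with such an energy $E'$ satisfies
\begin{equation}\label{grow}
\max_{|k|\le n}|\Psi(k)|\ge t\,|\Psi(0)| .
\end{equation}
Normalize $|\Psi(0)|=1$. In the orthonormal frames with first vector $\Psi(k)/|\Psi(k)|$, the one-step matrices are triangular. Multiplying them gives
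\[
\|M_{[a+1,b]}(x,E')\|\le\frac{|\Psi(b)|}{|\Psi(a)|}+\frac{|\Psi(a)|}{|\Psi(b)|}+A\sum_{a<k\le b}\frac{|\Psi(a)|\,|\Psi(b)|}{|\Psi(k-1)|\,|\Psi(k)|}.
\]
Suppose \eqref{grow} fails. If $|\Psi|\ge1/t$ throughout $[0,n]$ or throughout $[-n,0]$, then the corresponding matrix has norm at most $2t+Ant^3$. This contradicts regularity. Otherwise, let $a<0<b$ be the sites nearest to $0$ at which $|\Psi|<1/t$. Then $b-a\ge\theta_0n$, and $|\Psi|\ge1/(At)$ on $[a,b]$. So $\|M_{[a+1,b]}\|\le2A+2nA^3$, again a contradiction.

Now let $\psi_1,\dots,\psi_p$ be the normalized eigenvectors of $H_{[1,R]}(x)$ with eigenvalues in $[E-\sigma,E+\sigma]$. Call $k\in[1,R]$ \emph{good} if $n<k<R-n$ and $x+k\omega$ is regular. By \eqref{grow},
\[
\sum_{k\text{ good}}|\psi_j(k)|^2\le2(2n+1)t^{-2}\le\tfrac12 .
\]
Since $\sum_j|\psi_j(k)|^2\le1$ for each $k$, the number $p$ is at most twice the number of sites that are not good. Integrate over $x$, divide by $R$, and let $R\to\infty$. This gives $\cN([E-\sigma,E+\sigma])\le2(2n+1)^2e^{-\gamma\theta_0n}$.
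\end{proof}

\section{The Green Function and Cuts}

For $E\notin\cS$, let $\psi_\pm$ be the solutions that decay at $\pm\infty$, normalized by $\det(\Psi_-,\Psi_+)=1$. Then $G(m,n)=\psi_-(m)\psi_+(n)$ for $m\le n$, and $\psi_-(n+1)\psi_+(n)=G(n,n+1)+1$. Put
\[
p(m,n)=|\Psi_-(m)|\,|\Psi_+(n)|\quad(m\le n),\qquad g(n)=p(n,n)\ge1 .
\]
We first show that $G$ decays at \emph{every} phase.

\begin{prop}\label{decay}
For all $x\in\T$, $E\in U\setminus\cS$ and $m\le n$,
\[
|G(m,n)|\le p(m,n)\le C\dist(E,\cS)^{-2}e^{-\gamma(n-m)} .
\]
\end{prop}

\begin{proof}
Let $\Delta=1/\dist(E,\cS)$. For $m<n$, the number $p=p(m,n)$ is the Hilbert--Schmidt norm of a $2\times2$ block of $G$. So $p\le2\Delta$, and similarly $g\le C\Delta$. We may thus assume $n-m\ge n_0$. Expanding $M=M_{[m+1,n]}$ in the basis $\Psi_\pm$ gives
\[
\|M\|\le p+g(m)g(n)/p .
\]
If $\|M\|\ge4\Delta$, this implies $p\le C\Delta^2/\|M\|$. If $\|M\|<4\Delta$, the same bound follows from $p\le2\Delta$. By \eqref{LD}, the claim therefore holds off a set of phases of measure $e^{-\gamma(n-m)}$. Every $x$ is within $e^{-\gamma(n-m)}$ of the complement of that set, and $G$ is Lipschitz in $x$ with constant $C\Delta^2$.
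\end{proof}

From now on $\sigma>0$ is sufficiently small, and
\[
N=\lceil20\gamma^{-1}\log(1/\sigma)\rceil,\qquad\Lambda=[-2N,2N].
\]

\begin{lemma}\label{rat}
Let $E\in U$ with $|\Im E|\ge\sigma^3$, and let $|m|,|n|\le N$.
\begin{enumerate}
\item[(a)] For real $x$ we have $|G(m,n)-G_\Lambda(m,n)|\le\sigma^6$ and $|f_\Lambda|\ge|\Im E|$.
\item[(b)] There is a constant integer $d\ge1/\alpha$ with the following property. For every interval $I$ with $|I|\le\sigma^{\alpha/4}$ there are polynomials $P_m,Q$ in $x$ of degree at most $d$, with $Q$ independent of $m$ and nonzero on $I$, such that $|G(m,m)-P_m/Q|\le\sigma^5$ on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the resolvent identity,
\[
G(m,n)-G_\Lambda(m,n)=G_\Lambda(m,-2N)G(-2N-1,n)+G_\Lambda(m,2N)G(2N+1,n).
\]
By Proposition \ref{decay} this is $O(\sigma^{-3}\sigma^{-6}\sigma^{20})$. Also $1/f_\Lambda=G_\Lambda(-2N,2N)$. This proves (a).

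The numerator and the denominator in \eqref{cramer} are holomorphic and bounded by $e^{CN}\le\sigma^{-C'}$ on $|\Im z|\le\rho$. Let $P_m$ and $Q$ be their Taylor polynomials of degree $d$ at the center of $I$. The errors on $I$ are at most $\sigma^{-C'}(2|I|/\rho)^{d+1}$, which is below $\sigma^{20}$ for a large constant $d$. Since $|f_\Lambda|\ge\sigma^3$ and $\|G_\Lambda\|\le\sigma^{-3}$, part (b) follows.
\end{proof}

For $E\in U$ with $\Im E=\sigma$, define
\[
w_x(c)=\Im G(c,c)+\Im G(c+1,c+1).
\]
We think of the bond $(c,c+1)$ as a \emph{cut} when $w_x(c)$ is small.

\begin{lemma}\label{cut}
There is a constant $\theta\in(0,1)$ such that, for every $x$, any $N$ consecutive integers include some $c$ with $w_x(c)\le\sigma^\theta$.
\end{lemma}

\begin{proof}
Put
\[
\varrho(n)=\frac{|\Psi_-(n)|}{|\Psi_+(n)|},\qquad J_-(n)=\sigma\sum_{k\le n}|\psi_-(k)|^2,\qquad J_+(n)=\sigma\sum_{k>n}|\psi_+(k)|^2 .
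\]
The identity $\Im G(n,n)=\sigma\sum_k|G(n,k)|^2$ gives
\begin{equation}\label{w}
w_x(n)=J_-(n)|\Psi_+(n)|^2+J_+(n)|\Psi_-(n)|^2=g(n)\Bigl(\frac{J_-(n)}{\varrho(n)}+J_+(n)\varrho(n)\Bigr).
\end{equation}
On the other hand, $w_x(n)\le|G(n,n)|+|G(n+1,n+1)|\le g(n)$. Hence
\begin{equation}\label{J}
J_-\le\varrho,\qquad J_+\le1/\varrho .
\end{equation}
The unit vectors $\Psi_\pm(n)/|\Psi_\pm(n)|$ have determinant $1/g(n)$. So, up to a unimodular factor, they differ by at most $2/g(n)$. Therefore
\begin{equation}\label{step}
|\log\varrho(n+1)-\log\varrho(n)|\le2A^2/g(n).
\end{equation}

Let $\ell=\lfloor\log(1/\sigma)/(4\log A)\rfloor$. Let $m$ be the first of the given integers, and let $n\in[N/2,N)$ be a multiple of $\ell$. By Proposition \ref{decay},
\[
\frac{\varrho(m+n)}{\varrho(m)}=\frac{g(m)g(m+n)}{p(m,m+n)^2}\ge e^{\gamma n}.
\]
So $\log\varrho$ increases by at least $\gamma\ell$ across some block $[c_0,c_0+\ell]\subset[m,m+n]$. In doing so it crosses the range $\log\varrho(c_0)+[\gamma\ell/3,2\gamma\ell/3]$ in at most $\ell$ bounded steps. One of the steps starting in this range, say at the site $c$, is therefore at least $\gamma/4$. By \eqref{step}, $g(c)\le C$. Also
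\[
\varrho(c_0)\le e^{-\gamma\ell/3}\varrho(c),\qquad \varrho(c)\le e^{-\gamma\ell/3}\varrho(c_0+\ell).
\]
On the block, $|\Psi_\pm(k)|^2\le A^{2\ell}|\Psi_\pm(c)|^2\le C\sigma^{-1/2}\varrho(c)^{\mp1}$. Using \eqref{J} at the two ends of the block, we get
\[
J_-(c)\le\varrho(c_0)+C\ell\sigma^{1/2}\varrho(c),\qquad J_+(c)\le\frac1{\varrho(c_0+\ell)}+\frac{C\ell\sigma^{1/2}}{\varrho(c)} .
\]
Now \eqref{w} gives $w_x(c)\le C(e^{-\gamma\ell/3}+\ell\sigma^{1/2})$.
\end{proof}

Next we make the cuts independent of the phase. Put $s=\sigma^{\theta/(8d)}$.

\begin{lemma}\label{cuts}
Let $I$ be an interval with $|I|\le\sigma^{\alpha/4}$. There exist $-N\le c_1<0\le c_2<N$, and a union $Z$ of at most $d$ intervals of length $2s|I|$, such that
\[
w_x(c_1),\ w_x(c_2)\le\sigma^{\theta/2}\qquad\text{for all }x\in I\setminus Z .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{cut}, each of the ranges $[-N,-1]$ and $[0,N-1]$ contains some $c$ such that $w_x(c)\le\sigma^\theta$ on a set $Y\subset I$ of measure at least $|I|/N$. By Lemma \ref{rat}, $w_x(c)$ is within $2\sigma^5$ of $F/|Q|^2$ on $I$, where $F=\Im((P_c+P_{c+1})\overline Q)$ is a real polynomial of degree at most $2d$. The Remez inequality gives
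\[
\max_I|F|\le(4|I|/\mes Y)^{2d}\sup_Y|F|\le3(4N)^{2d}\sigma^\theta\max_I|Q|^2 .
\]
Let $Z$ be the $s|I|$-neighborhood of the real parts of the zeros of $Q$. For $x\in I\setminus Z$, factoring $Q$ shows that $\max_I|Q|\le(2/s)^d|Q(x)|$. Hence $w_x(c)\le3(8N)^{2d}\sigma^{3\theta/4}+2\sigma^5$.
\end{proof}

\section{Separation of the Gaps}

This section is devoted to the central estimate of the paper.

\begin{prop}\label{sep}
There exist $\eta,\sigma_0>0$ with the following property. Let $\sigma\le\sigma_0$ and $\delta=\sigma^{1+\eta}$. Let $E_-\le E_+\le E_-+\sigma$, with $\dist(E_-,K)<r_0/2$. If $(E_--\delta,E_-)$ and $(E_+,E_++\delta)$ are disjoint from $\cS$, then so is $[E_-,E_+]$.
\end{prop}

We argue by contradiction, assuming that $B=\cS\cap[E_-,E_+]$ is not empty. We take $\eta\le\theta/8$, so that $\sigma^2\le\delta\le\sigma$. The constants $C$ below do not depend on $\eta$.

Let $\cC\subset U$ be the rectangular contour with vertical sides through $E_--\delta/2$ and $E_++\delta/2$ and horizontal sides at heights $\pm\sigma$. On $\cC$ we have $\max(\delta/2,|\Im E|)\le\dist(E,\cS)\le2\sigma$. Hence
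\begin{equation}\label{len}
\oint_\cC\frac{|dE|}{\dist(E,\cS)}\le C\log\frac{2\sigma}\delta .
\end{equation}
The spectral projection of $H(x)$ onto $B$ is $\Pi_x=-\frac1{2\pi i}\oint_\cC G\,dE$. For $-N\le c_1<c_2<N$, let $\chi$ be the indicator of $(c_1,c_2]$ and put
\[
\nu(x)=\tr\chi\Pi_x\chi=\sum_{c_1<m\le c_2}\Pi_x(m,m).
\]
This is a continuous function of $x$. We evaluate $w_x$ at the energy $E_*=E_-+i\sigma$.

\begin{lemma}\label{int}
$\dist(\nu(x),\Z)\le C(\sigma/\delta)^2\bigl(w_x(c_1)+w_x(c_2)\bigr)^2$.
\end{lemma}

\begin{proof}
Let $X=\Pi_x\chi(1-\Pi_x)$, and let $t_j\in[0,1]$ be the eigenvalues of $\chi\Pi_x\chi$. Then
\[
\dist(\nu(x),\Z)\le2\sum_jt_j(1-t_j)=2\|X\|_{HS}^2 .
\]
We have $[H,X]=\Pi_x[H,\chi](1-\Pi_x)$. The commutator $[H,\chi]$ is a signed sum of the four matrix units $e_{ij}$ with $\{i,j\}=\{c_1,c_1+1\}$ or $\{c_2,c_2+1\}$. Left and right multiplication by $H$ are commuting self-adjoint operators on the Hilbert--Schmidt class. Their joint spectral measure at $e_{ij}$ is $\mu_i\otimes\mu_j$, where $\mu_i$ is the spectral measure of $H(x)$ at the site $i$. Thus
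\[
\|X\|_{HS}\le\sum_{(i,j)}\Bigl(\int_B\int_{\cS\setminus B}\frac{d\mu_j(t')\,d\mu_i(t)}{(t-t')^2}\Bigr)^{1/2}.
\]
Here $|t-t'|\ge\delta$ and $|t-E_*|\le2\sigma$, so $|t'-E_*|\le3(\sigma/\delta)|t-t'|$. It follows that
\[
\frac1{(t-t')^2}\le36\Bigl(\frac\sigma\delta\Bigr)^2\frac{\sigma}{|t-E_*|^2}\,\frac{\sigma}{|t'-E_*|^2}.
\]
Each double integral is therefore at most $36(\sigma/\delta)^2\,\Im G(i,i)\,\Im G(j,j)$, evaluated at $E_*$.
\end{proof}

To rule out abrupt jumps of $\nu$ we use the mean oscillation
\[
\osc_IF=|I|^{-2}\int_I\int_I|F(x)-F(y)|\,dx\,dy .
\]
By a \emph{chain} we mean closed intervals $I_0\supset I_1\supset\cdots$ with $|I_j|=2^{-j}|I_0|$.

\begin{lemma}\label{oscrat}
Let $(I_j)$ be a chain, and let $R=P/Q$ with $\deg P,\deg Q\le d$. If $|R|\le1$ on $I_0$, then $\sum_j\osc_{I_j}R\le C(d)$.
\end{lemma}

\begin{proof}
We may assume that $|I_0|=1$ and $\bigcap I_j=\{0\}$. Suppose that $t\le1$ and that $Q$ has no zeros with $t/2\le|z|\le2t$. Factoring $Q$ gives $\max_{|z|\le t}|Q|\le3^d\min_{|z|=t}|Q|$. We have $|P|\le|Q|$ on $I_0\cap[-t,t]$, an interval of length at least $t$. By equivalence of norms on polynomials of degree at most $d$, we conclude that $|R|\le C(d)$ on $|z|=t$.

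Let $k_j$ be the largest integer $k\in[0,j]$ such that $Q$ has no zeros with $2^{-j-k}<|z|<2^{-j+k}$. If $k=k_j\ge6$, then $R$ is holomorphic and bounded by $C(d)$ on $2^{-j-k+2}\le|z|\le2^{-j+k-2}$. By Cauchy's formula, $R$ is within $C(d)2^{-k/2}$ of a constant on $2^{-j-k/2}\le|z|\le2^{-j}$. This covers all of $I_j$ except a portion of relative measure $2^{1-k/2}$. Hence $\osc_{I_j}R\le C(d)2^{-k_j/2}$, and this bound is trivial for $k_j<6$.

If $k_j=k$, then either $j=k$, or some zero $z$ of $Q$ satisfies $k\le|j+\log_2|z||<k+1$. So each value $k$ is taken at most $2d+1$ times.
\end{proof}

\begin{lemma}\label{oscnu}
If $(I_j)$ is a chain with $|I_0|\le\sigma^{\alpha/4}$ and $j_1\le\log(1/\sigma)$, then
\[
\sum_{0\le j<j_1}\osc_{I_j}\nu\le C\log(2\sigma/\delta).
\]
\end{lemma}

\begin{proof}
Let $T(x,E)=\sum_{c_1<m\le c_2}G(m,m)=\int(t-E)^{-1}d\mu(t)$. The measure $\mu$ is supported on $\cS$ and has mass at most $2N$. We first show that only a bounded part of this mass lies near $E_-$, by the argument of \cite{CS}.

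The function $\phi(r)=\log|f_\Lambda(x,E_-+ir)|$ is convex in $\log r$, and $\phi'(r)=\Im\tr G_\Lambda(E_-+ir)$. Also $\phi(1)\le CN$ and $\phi(r)\ge\log r$. At $r=\sqrt\sigma$ convexity therefore gives $r\phi'(r)\le C$. By Lemma \ref{rat}(a),
\[
\mu([E_--r,E_-+r])\le2r\,\Im T(x,E_-+ir)\le2r(\phi'(r)+1)\le C .
\]
Consequently, for all real $x$ and all $E\in\cC$,
\begin{equation}\label{T}
|T(x,E)|\le\frac C{\dist(E,\cS)}+\frac{4N}{\sqrt\sigma}\le\frac{C'}{\dist(E,\cS)} .
\end{equation}
If $E\in\cC$ and $|\Im E|\ge\sigma^3$, then on $I_0$ the function $T(\cdot,E)$ is within $2N\sigma^5$ of $\sum_mP_m/Q$. So \eqref{T} and Lemma \ref{oscrat} give
\[
\sum_{0\le j<j_1}\osc_{I_j}T(\cdot,E)\le\frac C{\dist(E,\cS)} .
\]
Now use $\nu=-\frac1{2\pi i}\oint_\cC T\,dE$ and \eqref{len}. By \eqref{T}, the part of $\cC$ with $|\Im E|<\sigma^3$ contributes at most $Cj_1\sigma^3/\delta\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sep}]
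Call an interval $J$ of phases \emph{heavy} if $\int_J\Pi_x(0,0)\,dx\ge|J|/N^2$.

\emph{Step 1. There is a heavy interval of length $\sigma^4$.} Let $p_0=\max_x\Pi_x(0,0)$. All entries of $\Pi_x$ are bounded by $p_0$. By Proposition \ref{decay}, we also have $|\Pi_x(m,n)|\le C\sigma^{-3}e^{-\gamma|m-n|}$. Since $B\ne\emptyset$, Schur's test gives
\[
1=\|\Pi_x\|\le(2N+1)p_0+\tfrac12 .
\]
So $p_0\ge1/(5N)$. The contour formula shows that $\Pi_x$ is Lipschitz in $x$ with constant $C\sigma^{-3}$, and the claim follows.

\emph{Step 2. If $J$ is heavy and $|J|\le\sigma^{\alpha/2}$, then there is a heavy interval of length $s^{-1/3}|J|$.} Let $I\supset J$ have this length. Since $d\ge1/\alpha$, we have $|I|\le\sigma^{\alpha/4}$. Take $c_1,c_2,Z$ from Lemma \ref{cuts}. Then $\mes Z\le2ds^{2/3}|J|$, and by Lemma \ref{int},
\begin{equation}\label{near}
\dist(\nu(x),\Z)\le C\sigma^{\theta-2\eta}\le\sigma^{\theta/2}\qquad(x\in I\setminus Z).
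\end{equation}
Since $J$ is heavy, $\nu(x)\ge\Pi_x(0,0)\ge1/(2N^2)$ on a subset of $J\setminus Z$ of measure at least $|J|/(3N^2)$. This subset meets some component $J'$ of $J\setminus Z$ with
\[
|J'|\ge\frac{|J|}{3(d+1)N^2}.
\]
By \eqref{near} and continuity, $\nu\ge3/4$ on all of $J'$.

Let $Y=\{x\in I:\nu(x)\ge1/2\}$. We claim that $Y$ has density greater than $1/2$ in every subinterval of $I$ of length $|J'|$. If not, sliding $J'$ produces an interval $I_0\subset I$ of this length in which the density is exactly $1/2$. Such an interval contains one of half its length with density exactly $1/2$, again by sliding. We obtain a chain $(I_j)$ in which every interval has density $1/2$.

For $j<j_1:=\lfloor\frac13\log(1/s)\rfloor$ we have $|I_j|\ge s^{1/3}|J'|\ge8\mes Z$. By \eqref{near}, $\nu\ge3/4$ on at least $3/8$ of $I_j$, and $\nu\le1/4$ on at least $3/8$ of $I_j$. So $\osc_{I_j}\nu\ge1/8$. Lemma \ref{oscnu} now gives
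\[
\frac18\Bigl\lfloor\frac\theta{24d}\log\frac1\sigma\Bigr\rfloor\le C\eta\log\frac1\sigma+C .
\]
This is false if $\eta$ is fixed small enough and $\sigma\le\sigma_0$. The claim follows.

Disjoint intervals of length $|J'|$ fill at least half of $I$, so $\int_I\nu\ge|I|/8$. Hence some $m\in(c_1,c_2]$ satisfies $\int_I\Pi_x(m,m)\,dx\ge|I|/(16N)$. Since $\Pi_x(m,m)=\Pi_{x+m\omega}(0,0)$, the interval $I+m\omega$ is heavy.

\emph{Step 3.} Iterating Step 2, we reach a heavy interval of length between $\sigma^{\alpha/2}$ and $\sigma^{\alpha/4}$. Thus
\[
\cN(B)=\int_\T\Pi_x(0,0)\,dx\ge\sigma^{\alpha/2}/N^2 .
\]
For small $\sigma$ this contradicts the bound $\cN(B)\le C\sigma^\alpha$ of Proposition \ref{wegner}.
\end{proof}

\section{Proofs of Theorems H and G}\label{sec:proofs}

\begin{proof}[Proof of Theorem H]
Let $E\in\cS$ with $\dist(E,K)<r_0/4$, and let $\sigma$ be small. Apply Proposition \ref{sep} with $2\sigma$ in place of $\sigma$. It shows that for at least one of the intervals $I=(E-\sigma,E)$, $I=(E,E+\sigma)$, all components of $I\setminus\cS$ are shorter than $t_0=(2\sigma)^{1+\eta}$.

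Consider the components with length in $[t,2t)$, where $t=2^{-j}t_0$ and $j\ge1$. Any two of them have a point of $\cS$ between them. By Proposition \ref{sep} again, their distance exceeds $t^{1/(1+\eta)}$. So there are at most $1+\sigma t^{-1/(1+\eta)}$ such components. Summing over $j$,
\[
\mes(I\setminus\cS)\le\sum_{t=2^{-j}t_0}\bigl(2t+2\sigma t^{\eta/(1+\eta)}\bigr)\le C(\eta)\,\sigma^{1+\eta}.
\]
This is \eqref{dens}, after decreasing $\eta$ and $\sigma_0$.

For (a), take $K=\cS$. For (b), take $K=\cS\cap[E',E'']$ and $\sigma_0<\dist(\{E',E''\},\cS)$. In both cases \eqref{hom} extends to $\sigma>\sigma_0$ by monotonicity, with a smaller $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem G]
H\"older continuity is Proposition \ref{wegner}. The values of $\cN$ on $G_k$ and $G_l$ differ by at least $\|(k-l)\omega\|$, so the bound on the distance follows as well.

To bound $|G_k|$ we may discard finitely many gaps and assume that $\sigma=|G_k|/2$ is small. Let $E\in U$ be the midpoint of $G_k$. The solutions $\psi_\pm$ can be taken real. The vectors $\Psi_\pm(0)$ span transversal invariant lines that depend continuously on $x$. By the rotation number description of the gap labels \cite{JM,DS}, both lines turn through the same angle $\pm\pi k$ as $x$ goes around $\T$. Hence
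\[
\zeta(x)=\bigl(\psi_-(1)+i\psi_-(0)\bigr)\bigl(\psi_+(1)+i\psi_+(0)\bigr)=G(1,1)-G(0,0)+i\bigl(2G(0,1)+1\bigr)
\]
has winding number $\pm k$. Also $|\zeta|=g(0)\ge1$.

Replace $G$ in the last expression by $G_\Lambda$ at the energy $E+i\sigma^3$. By the resolvent identity and Lemma \ref{rat}(a), this changes $\zeta$ by $O(\sigma)$, so the winding number stays the same. By \eqref{cramer}, the new function is a quotient of two periodic holomorphic functions. Both are bounded by $\sigma^{-C}$ on $|\Im z|\le\rho$, and both have modulus at least $\sigma^3/2$ on $\R$.

For any such function $F$, the map $y\mapsto\int_\T\log|F(x+iy)|\,dx$ is convex. Its derivative at $0$ is $-2\pi$ times the winding number of $F$. That winding number is therefore $O(\log(1/\sigma))$. Thus $|k|\le C\log(1/\sigma)$.
\end{proof}

\section{The Almost Mathieu Operator}

Let $V(x)=2\lambda\cos2\pi x$. A shift of the phase makes $\lambda$ positive. By Aubry duality, the spectrum and the density of states at coupling $1/\lambda$ are those at coupling $\lambda$, rescaled by $1/\lambda$. So we assume $\lambda\ge1$. On the spectrum, the Lyapunov exponent equals $\log\lambda$ at coupling $\lambda$ and vanishes at coupling $1/\lambda$ \cite{BJ}. Since $\kappa\le1$, Theorem M(a) follows from Theorems H and G.

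Part (b) rests on the next inequality, which holds for any $V$. Let $E_0=\min\cS$ and let $T$ be the shift on $\ell^2(\Z)$. The lowest eigenvalue of $H_\Lambda$ strictly decreases when $\Lambda$ is enlarged. So $H_\Lambda-E_0$ is positive definite for every finite interval $\Lambda$.

\begin{lemma}\label{PF}
Let $q\ge2$ and $h_q=1/\max_xf_{q-1}(x,E_0)$. For every $x$,
\[
H(x)-E_0\ge-\frac{h_q}q\,(T^q+T^{-q}).
\]
\end{lemma}

\begin{proof}
Let $\cQ(\varphi)=\langle\varphi,(H(x)-E_0)\varphi\rangle\ge0$ for finitely supported $\varphi$. Fix $0\le r<q$, and minimize $\cQ$ subject to prescribed values $v_j=\varphi(r+jq)$. The minimum is a Schur complement of the form
\[
\cQ_r(v)=\sum_ja_j|v_j|^2-2\sum_jb_j\Re(v_j\overline{v_{j+1}}).
\]
Here $b_j$ is the corner entry of the Green function of the $q-1$ sites between $r+jq$ and $r+(j+1)q$. By \eqref{cramer}, $b_j\ge h_q$. Since $\cQ_r(|v|)\ge0$,
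\[
\cQ(\varphi)\ge\cQ_r(v)-\cQ_r(|v|)\ge2h_q\sum_j\bigl(|v_jv_{j+1}|-\Re(v_j\overline{v_{j+1}})\bigr)\ge-2h_q\sum_j\Re(v_j\overline{v_{j+1}}).
\]
Summing over $r$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem M(b)]
Let $\widehat H(\vartheta)$ be the operator \eqref{H} with potential $-2\lambda^{-1}\cos2\pi(\vartheta+k\omega)$, $k\in\Z$. Hats will indicate the objects attached to it. Thus $\widehat\cS=\cS/\lambda$, $\widehat E_0=E_0/\lambda$, and $\widehat L=0$ on $\widehat\cS$. For finitely supported $v$, apply Lemma \ref{PF} to
\[
\varphi(n)=e^{2\pi in\vartheta}\sum_k(-1)^kv(k)e^{2\pi ik(x+n\omega)},
\]
cut off to $|n|\le R$. Integrate over $x$, divide by $2R$, and let $R\to\infty$. The result is the form inequality
\begin{equation}\label{dual}
\widehat H(\vartheta)-\widehat E_0\ge-\frac{2h_q}{\lambda q}\cos2\pi q(\vartheta+k\omega),
\end{equation}
whose right side is a multiplication operator in $k$.

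Choose $\eps>0$ with $\frac12\log\lambda+2\eps<\beta(\omega)$. There are arbitrarily large $q$ with
\[
\xi:=\|q\omega\|\le e^{-(\frac12\log\lambda+2\eps)q}.
\]
For such $q$ put $t=e^{-(\log\lambda+2\eps)q}$, so that $\sqrt t/\xi\ge e^{\eps q}$. The uniform bound $\max_x\|M_n(x,E_0)\|\le e^{(L(E_0)+o(1))n}$ of \cite{Fur} gives $h_q/(\lambda q)\ge t$ for large $q$.

The sites $k$ at which the cosine in \eqref{dual} is at most $-1/2$ form intervals, which we call \emph{barriers}. Each has $1/(3\xi)+O(1)$ sites, and there are $\xi$ barriers per unit length. On a barrier $\Lambda=[a,b]$ we have $\widehat H_\Lambda-\widehat E_0\ge t$. Let $E=\widehat E_0-r$ with $0<r<1$, and let $\mu=\sqrt t/2$. As in \cite{CT},
\[
\Re\bigl(e^{\mu k}(\widehat H_\Lambda-E)e^{-\mu k}\bigr)\ge t-2(\cosh\mu-1)\ge t/2 .
\]
Hence $1/\widehat f_\Lambda=\widehat G_\Lambda(b,a)\le(2/t)e^{-\mu(b-a)}$, and so $\widehat f_\Lambda\ge(t/2)e^{\mu/(4\xi)}$.

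On an arbitrary interval, the determinant at $E$ is positive and the Green function has norm at most $1/r$. By \eqref{cramer}, this gives $\widehat f_{[a,b]}\ge r$ and $\widehat f_{[a,b]}\ge r\widehat f_{[a,c-1]}\widehat f_{[c+1,b]}$ for $a\le c\le b$. Split a long interval at the two neighbors of each barrier. Letting its length tend to infinity, we find
\[
\widehat L(\widehat E_0-r)\ge\xi\Bigl(\frac\mu{4\xi}+\log\frac t2-3\log\frac1r\Bigr).
\]
Take $r=\exp(-e^{\eps q/2})$. For large $q$ we obtain
\begin{equation}\label{bad}
\widehat L(\widehat E_0-r)\ge\mu/5\ge\bigl(\log(1/r)\bigr)^{-C}
\end{equation}
along a sequence $r\to0$. Since $\widehat L(\widehat E_0)=0$, the Thouless formula shows that the integrated density of states is not H\"older continuous at the bottom of the spectrum.

Suppose now that $\widehat\cS$ satisfies \eqref{hom}. Let $m(r)=\sup\{\widehat L(E):E\in\C,\ |E-\widehat E_0|\le r\}$. By monotonicity in $|\Im E|$, the number $m(r)$ is at most the supremum of $\widehat L$ on the segment $\widehat E_0+[-r,r]+ir$. Consider the upper half-disk of radius $4r$ centered at $\widehat E_0$. Seen from that segment, the set $\widehat\cS\cap(\widehat E_0-r,\widehat E_0+r)$ has harmonic measure at least $c\tau$. The subharmonic function $\widehat L$ vanishes on this set. So $m(r)\le(1-c\tau)m(4r)$ for small $r$. Thus $m(r)$ decays like a power of $r$, contrary to \eqref{bad}.
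\end{proof}

\begin{proof}[Proof of Theorem M(c)]
Fix $\lambda>1$ and let $b_*=\frac12\log\lambda$. For irrational $\omega$ define
\[
\tau(\omega)=\min\Bigl\{\frac12,\ \inf_{E\in\cS_\omega,\ 0<\sigma\le1}\frac{\mes(\cS_\omega\cap(E-\sigma,E+\sigma))}\sigma\Bigr\}.
\]
Then $\cS_\omega$ is homogeneous exactly when $\tau(\omega)>0$. On the irrationals, $\cS_\omega$ is continuous in the Hausdorff metric \cite{AMS} and has measure $4(\lambda-1)$ \cite{JK}. The first fact shows that $\tau$ is upper semicontinuous. Together they show that $\mes(\cS_\omega\triangle\cS_{\omega_0})\to0$ as $\omega\to\omega_0$.

We claim that $\tau$ is continuous on $\cD(b,q_*)$ when $b<b_*$. Let $\omega\to\omega_0$ in this set, and apply Proposition \ref{ldt} with $K=\cS_{\omega_0}$. Eventually $\cS_\omega$ lies within $r_0/4$ of $K$. The proof of Theorem H then gives $\sigma_0>0$, independent of $\omega$, such that the ratios in the definition of $\tau$ are at least $1/2$ for $\sigma\le\sigma_0$. For $\sigma_0\le\sigma\le1$, the infimum of the ratios converges by the two facts above. This proves the claim.

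\emph{A homogeneous example.} Let $\omega_1$ have all partial quotients $a_k$ equal to $1$. By (a), $\tau(\omega_1)>0$. Given $\omega_j$, whose partial quotients are eventually $1$, form $\omega_{j+1}$ by replacing one distant $a_{k+1}$ with $\lceil\exp((1-\frac1{2j})b_*q_k)\rceil$. As $k\to\infty$, these frequencies tend to $\omega_j$ inside a fixed set $\cD(b,q_*)$ with $b<b_*$. So we can arrange that $\tau(\omega_{j+1})\ge\tau(\omega_j)-2^{-j-1}\tau(\omega_1)$. The limit $\omega$ has $\beta(\omega)=b_*$. By upper semicontinuity, $\tau(\omega)\ge\tau(\omega_1)/2$.

\emph{A non-homogeneous example.} At stage $j$, continue the partial quotients chosen so far by the rule $a_{k+1}=\lceil\exp((b_*+1/j)q_k)\rceil$. The resulting frequency has $\tau=0$, by (b). By upper semicontinuity, $\tau<1/j$ for all irrationals that share a long enough initial block with it. Keep such a block, longer than the previous one, and pass to stage $j+1$. The limit has $\beta=b_*$ and $\tau=0$.
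\end{proof}

\begin{remark}\label{sharp}\upshape
Let $\kappa\ge1$ be an integer, and let $V(x)=2\lambda\cos2\pi\kappa x$ with $\lambda>1$. On the spectrum, the Lyapunov exponent is $\log\lambda$ and the acceleration is $\kappa$ \cite{Avi}. This is the almost Mathieu operator with frequency $\kappa\omega$. Choose $\omega$ so that the limit superior defining $\beta(\omega)$ is attained along denominators divisible by $\kappa$. This is possible for any prescribed $\beta(\omega)>0$, since two bounded partial quotients suffice to make a denominator divisible by $\kappa$. Then $\beta(\kappa\omega)\ge\kappa\beta(\omega)$. By Theorem M(b), both homogeneity and H\"older continuity fail whenever $\log\lambda<2\kappa\beta(\omega)$.
\end{remark}

\end{document}
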